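# Price's law on Myers–Perry black holes in every odd dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Peters proved the sharp $t^{-3}$ tail for scalar waves on five-dimensional subextremal Myers–Perry black holes, assuming real mode stability. We prove the sharp $t^{-(D-2)}$ law, with its global profile and constant, in every odd spacetime dimension $D\ge5$ and for all subextremal spins, apart from at most finitely many azimuthal numbers. There are no exceptional azimuthal numbers if $D=5$, or if $D\ge7$ and the black hole has a single spin of any size. In these cases, and for all nearby parameters, Price's law holds without any spectral hypothesis.

## 1. Results

### 1.1 Setting

Let $N\ge2$, $d=2N$, $D=d+1$ and $\nu=(d-1)/2$. For $y\in S^{d-1}$ write $y_{2j-1}+iy_{2j}=\varrho_je^{i\phi_j}$. Given $\mu>0$ and $a\in\mathbb R^N$, set
$$x=r^2,\quad \Pi=\prod_j(x+a_j^2),\quad F=\sum_j\frac{x\varrho_j^2}{x+a_j^2},\quad f=1-\frac{\mu x}{\Pi},\quad J=\frac\Pi r .$$
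The Myers–Perry metric is
$$g=-dt^2+\frac{1-f}F\Big(dt-\sum_j a_j\varrho_j^2d\phi_j\Big)^2+\frac Ff\,dr^2+\sum_j(x+a_j^2)(d\varrho_j^2+\varrho_j^2d\phi_j^2).$$
It is *subextremal* if $f$ has a positive zero and the largest one, $r_+=\sqrt{x_+}$, is simple. For $N=2$ this means $(|a_1|+|a_2|)^2<\mu$. For $N\ge3$ and $a=(a_1,0,\dots,0)$, all values of $\mu$ and $a_1$ are subextremal.

Fix $0<r_1<r_+$ with $f<0$ on $[r_1,r_+)$. Let $\chi_0(r)$ be smooth, equal to $1$ near $[r_1,r_+]$ and to $-1$ for large $r$. In the coordinates
$$t_*=t+\int\frac{\chi_0\,dr}f,\qquad \phi_j^*=\phi_j+\int\frac{\chi_0a_j\,dr}{(x+a_j^2)f},$$
the metric extends to $\mathbb R\times X$, where $X=[r_1,\infty)\times S^{d-1}$. Put
$$\Box=-\operatorname{div}\operatorname{grad},\qquad P(\sigma)=e^{i\sigma t_*}\Box e^{-i\sigma t_*},\qquad \Omega_{\alpha\beta}=y_\alpha\partial_\beta-y_\beta\partial_\alpha .$$

Let $\mathcal A^s$ consist of the smooth functions on $X$ all of whose derivatives along $r\partial_r$ and $\Omega_{\alpha\beta}$ are $O(r^{-s+\epsilon})$ for every $\epsilon>0$. A *mode* is a nonzero $u\in\mathcal A^\nu$ with $P(\sigma)u=0$ and $\operatorname{Im}\sigma\ge0$. A function has *azimuthal number* $m\in\mathbb Z^N$ if $\partial_{\phi_j}u=im_ju$ for all $j$. Let $\mathcal E$ be the set of azimuthal numbers of modes. Mode stability means $\mathcal E=\emptyset$.

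### 1.2 Main theorems

**Theorem 1.** *For every $N\ge2$ and all subextremal $(\mu,a)$, the set $\mathcal E$ is finite and $0\notin\mathcal E$. Let $h\in C_c^\infty(\mathbb R\times X)$ have no Fourier component with $m\in\mathcal E$, and let $\Phi$ be the forward solution of $\Box\Phi=h$. Put*
$$W=[t_*(t_*+2r)]^{-\nu},\qquad c_d=\frac1{2\pi^\nu\Gamma(1-\nu)},\qquad M=\int_{r>r_+}h\,d\mathrm{vol}_g .$$
*Then for every $\epsilon>0$ and every product $Z$ of the fields $t_*\partial_{t_*}$, $r\partial_r$, $\Omega_{\alpha\beta}$,*
$$|Z(\Phi-c_dMW)|\le C_{Z,\epsilon}\,t_*^{-1+\epsilon}\,W\qquad(t_*\ge1,\ r\ge r_1).$$
*In particular $\Phi=c_dMt_*^{-(D-2)}+O(t_*^{-(D-1)+\epsilon})$ for bounded $r$, and*
$$\lim_{r\to\infty}r^\nu\Phi=c_dM(2t_*)^{-\nu}+O(t_*^{-\nu-1+\epsilon}).$$

**Theorem 2.** *The set of subextremal parameters with $\mathcal E=\emptyset$ is open. It contains*

1. *all subextremal parameters when $N=2$;*
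2. *all $(\mu,a_1,0,\dots,0)$ with $\mu>0$ and $a_1\in\mathbb R$, for every $N\ge3$.*

*On this set, Theorem 1 holds for every $h\in C_c^\infty$.*

The Cauchy problem with smooth compactly supported data reduces to the forward problem by a cutoff in time. I do not prove that $\mathcal E=\emptyset$ for all multiply spinning black holes with $N\ge3$.

### 1.3 Previous work and what is new

Peters [P] proved these asymptotics for $D=5$ under the assumption of real mode stability, together with normal hyperbolicity of the trapping in that dimension. Also for $D=5$, Cvetič, Pope, Whiting and Zhang [CPWZ] excluded growing separated modes, and Laul, Metcalfe, Tikare and Tohaneanu [LMTT] proved local energy decay for small spins.

The recent preprint [SW] studies five-dimensional mode stability for $a_1\ge a_2>0$ through an isospectral radial equation. I have seen only part of it, and I claim no priority for mode stability in that case. The proof below is different and includes vanishing spins.

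For rotating black holes with $D\ge7$, I know of no earlier proof of Price's law, or of mode stability or normal hyperbolicity at large spin. Scalar stability of ultraspinning black holes was supported by numerical work [CSY, MI]. Hintz [H1] obtained the profile $W$ on asymptotically flat spacetimes under spectral hypotheses.

The main new results are Theorem 1 for $D\ge7$ and Theorem 2(2). They rest on two new arguments:

- An interlacing property of the radial potential shows that trapping is normally hyperbolic in all odd dimensions, for all subextremal spins (§3). Parity matters: for $D=6$ there are stably bound null orbits [I].
- A flux that is monotone along a curve in the complex $x$-plane excludes real modes at arbitrarily large spin (§5.3).

The general microlocal estimates that we use are quoted in §4.

## 2. The wave operator

Put $b_{2j-1}=b_{2j}=a_j^2$ and $\tau_\alpha=(x+b_\alpha)^{-1}$. Define
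$$\mathsf K=\partial_t+\sum_j\frac{a_j}{x+a_j^2}\partial_{\phi_j},\qquad \mathsf L=x\sum_{\alpha<\beta}\tau_\alpha\tau_\beta\Omega_{\alpha\beta}^2 .$$
By Lagrange's identity, the last sum in $g$ has dual metric $\mathsf L/F$. Inverting the remaining rank-one perturbation gives $d\mathrm{vol}_g=JF\,dt\,dr\,dy$ and
$$-F\Box=J^{-1}\partial_rJf\partial_r-\frac{1-f}f\mathsf K^2-F\partial_t^2+\mathsf L. \tag{1}$$
In $r>r_+$, the covector $dt$ is timelike and $g(\mathsf K,\mathsf K)=-fF<0$.

Passing to starred coordinates replaces $\partial_r$ by $\partial_r+\chi_0\mathsf K/f$. For large $r$, the resulting operator depends on $\mu$ only through $\partial_rJf\partial_r$. Setting $\mu=0$ gives the Minkowski operator $\Box_0$, with Minkowski time $T=t_*+r$ and Euclidean radius
$$\rho=\Big(r^2+\sum a_j^2\varrho_j^2\Big)^{1/2}=r+O(r^{-1}).$$
Thus for large $r$,
$$\Box-\Box_0=\frac\mu{JF}\partial_rr\partial_r,\qquad \Box=2r^{-\nu}\partial_{t_*}\partial_rr^\nu+r^{-2}Q. \tag{2}$$
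Here $Q$ has order two in $\partial_{t_*},r\partial_r,\Omega_{\alpha\beta}$, with coefficients smooth in $(1/r,y)$.

For fixed $\omega$, the angular operators $\mathsf G(x)=\omega^2F+\mathsf L$ commute for different $x$. Indeed, for distinct $b_\alpha$,
$$\frac{\mathsf G(x)}x=\sum_\alpha\tau_\alpha\Big(\omega^2y_\alpha^2+\sum_{\beta\ne\alpha}\frac{\Omega_{\alpha\beta}^2}{b_\beta-b_\alpha}\Big).$$
The operators in parentheses commute, because $\Omega_{\alpha\beta}$ commutes with $y_\alpha^2+y_\beta^2$, with $\Omega_{\alpha\gamma}^2+\Omega_{\beta\gamma}^2$, and with terms involving neither index. Coincident $b_\alpha$ follow by continuity. Likewise, the symbols Poisson commute. These are Uhlenbeck's integrals [M], and they give the known separability of (1) [FKK].

## 3. Null geodesics

Write covectors as $-\omega\,dt+\xi\,dr+\eta$, with $\eta\perp y$. Let $L_{\alpha\beta}=y_\alpha\eta_\beta-y_\beta\eta_\alpha$ and $m_j=L_{2j-1,2j}$. Define functions of $x$ by
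$$K=\omega-\sum_j\frac{a_jm_j}{x+a_j^2},\qquad G=\omega^2F-x\sum_{\alpha<\beta}\tau_\alpha\tau_\beta L_{\alpha\beta}^2,$$
$$S=K^2-G,\qquad V=K^2-fS=G+(1-f)S .$$
The Hamiltonian $\mathsf p=Fg^{-1}$ equals $f\xi^2-V/f$. By §2, these four functions of $x$ are conserved by its flow. On null bicharacteristics,
$$\dot r^2=4V,\qquad \ddot r=2\partial_rV. \tag{3}$$

**Lemma 3 (interlacing).** *There are $\lambda\ge0$, $\kappa\in\mathbb R$ and numbers*
$$0\ge s_1\ge z_1\ge z_2\ge s_2\ge\dots\ge s_{N-1}\ge z_{2N-3}\ge z_{2N-2}\ge-\max a_j^2$$
*such that*
$$\Pi^2G/x=(\omega^2x-\kappa)\prod_k(x-z_k),\qquad \Pi S=\lambda\prod_j(x-s_j).$$

*Proof.* The assertion is closed under limits. We may therefore take $0<a_1^2<\dots<a_N^2$ and generic $(\omega,y,\eta)$.

The polynomial $q_0=\Pi^2G/x$ has degree $2N-1$ and leading coefficient $\omega^2$. Also $q_0(-a_j^2)=-m_j^2\,\Pi'(-a_j^2)^2<0$. By Lagrange's identity,
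$$G/x=\Big(\sum\tau_\alpha y_\alpha^2\Big)\Big(\omega^2-\sum\tau_\alpha\eta_\alpha^2\Big)+\Big(\sum\tau_\alpha y_\alpha\eta_\alpha\Big)^2 .$$
The function $\sum\tau_\alpha y_\alpha^2$ has a zero in each gap $(-a_{j+1}^2,-a_j^2)$, and generically $q_0>0$ there. So $q_0$ has two roots $z_{2j}<z_{2j-1}$ in each gap and one root beyond $-a_1^2$. These are all its roots.

The double poles of $K^2$ and $G$ cancel, and so do their limits at infinity. Hence $\Pi S$ is a polynomial of degree at most $N-1$. We have $S(0)=K(0)^2>0$. On each interval $(z_{2j},z_{2j-1})$ we have $x<0<G/x$, so $S>0$. The sign of $\Pi$ alternates as we pass from $0$ through these intervals. This locates all $N-1$ roots of $\Pi S$ as claimed, and shows $\lambda>0$. ∎

Assume from now on that $(\omega,\eta)\ne0$. If $\omega=0$, then $G<0$ on $x>0$, so $\kappa>0$. Thus $G$ never has a multiple positive zero. It follows that
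$$S\ge0\quad\text{and}\quad K^2+S>0\qquad(x>0). \tag{4}$$
Indeed, a common zero of $K$ and $S$ would force $\lambda=0$ and would be a multiple zero of $G=K^2$.

**Proposition 4.** *Counted with multiplicity, $V$ has at most two zeros in $(x_+,\infty)$. If $\omega=0$, it has at most one.*

*Proof.* By Lemma 3, on $x>0$ the function $V$ is a positive multiple of $\mu\lambda-\varphi$, where
$$\varphi=(\kappa-\omega^2x)\frac{\prod(x-z_k)}{\prod(x-s_j)} .$$
The case $\lambda=0$ is clear. Otherwise all zeros lie below $x_*=\kappa/\omega^2$, with $x_*=\infty$ if $\omega=0$. We may assume $x_*>x_+$.

Let $n(z)=\#\{k:z_k>z\}-\#\{j:s_j>z\}$. Interlacing gives $(z_1-z)n(z)\ge0$, and $n=N-1>0$ near $-\infty$. On $(s_1,x_*)$,
$$\frac{\varphi'}\varphi=\int_{-\infty}^{s_1}\frac{n(z)\,dz}{(x-z)^2}-\int_{x_*}^\infty\frac{dz}{(z-x)^2},$$
and therefore
$$\Big((x-z_1)^2\frac{\varphi'}\varphi\Big)'=2(x-z_1)\left[\int_{-\infty}^{s_1}\frac{(z_1-z)n(z)}{(x-z)^3}dz-\int_{x_*}^\infty\frac{z-z_1}{(z-x)^3}dz\right].$$
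The bracket has strictly negative derivative. By Rolle's theorem, $\varphi'$ has at most two zeros in $(s_1,x_*)$, and $\varphi-\mu\lambda$ has at most three.

If $s_1>z_1$, then $\varphi\to+\infty$ as $x\downarrow s_1$. On the other hand $\varphi(x_+)\le\mu\lambda$, because $V(x_+)=K(x_+)^2$. So one zero lies in $(s_1,x_+]$.

If $s_1=z_1$, then $n\ge0$. Hence $\varphi'/\varphi$ has negative derivative, and there are at most two zeros altogether.

If $\omega=0$, the integrals from $x_*$ are absent. The bracket is then positive, and in the case $s_1=z_1$ so is $\varphi'$. Each count drops by one. ∎

**Proposition 5.** *Every subextremal metric has the following properties.*

1. *The only null covectors over $r=r_+$ with $\dot r=0$ are the conormals. At fibre infinity they form a radial source and a radial sink.*
2. *The trapped set is $\Gamma=\{r>r_+,\ \xi=V=\partial_rV=0\}$. On it, $\omega\dot t>0$. For $\omega=\pm1$ and modulo time translation, it is compact and normally hyperbolic, with smooth stable and unstable manifolds of codimension one.*
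3. *Every other exterior null bicharacteristic, in each direction, crosses the horizon, or tends to the radial sets in (1), to infinity, or to $\Gamma$. It cannot tend to $\Gamma$ in both directions.*

*Proof.* (1) Near the horizon, starred coordinates give
$$\mathsf p=f\xi_*^2-2K\xi_*+S,\qquad \xi_*=\xi+K/f .$$
At $r_+$, the equations $\mathsf p=\dot r=0$ mean $K=S=0$, so $(\omega,\eta)=0$ by (4). At the conormals, $\dot\xi_*=-f_r(r_+)\xi_*^2$ with $f_r(r_+)>0$. The quadratic form $(K^2+S)(x_+)$ in $(\omega,\eta)$ is conserved and positive definite. Thus $|\xi_*|^{-1}$ and $(K^2+S)(x_+)/\xi_*^2$ are defining functions that expand or contract exponentially under the rescaled flow, according to the sign of $\xi_*$.

(2) and (3). If $\omega\ne0$, then $V\to\omega^2>0$ at infinity. Proposition 4 leaves the following possibilities:

- $V$ has no zero, or one simple zero;
- $V$ has two simple zeros and is negative between them;
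- $\omega\ne0$, and $V$ has one double zero with $\partial_r^2V>0$ and is positive elsewhere on $(x_+,\infty)$.

If $K(x_+)=0$, then $V<0$ just outside the horizon by (4). So a curve reaching $r_+$ has $f\xi\to\pm K(x_+)\ne0$. Either $\xi_*$ stays bounded and the curve crosses the horizon, or $|\xi_*|\to\infty$. Together with the equations of motion (3), this identifies $\Gamma$ and proves assertion (3).

For a trapped covector, $V\ge0$ on $[x_+,\infty)$. By (4), $K$ has no zero there, so it has the sign of its limit $\omega$. Since $\mathsf K$ is future timelike, $\omega\dot t>0$.

For compactness, normalise $\omega^2+|\eta|^2=1$. Trapped radii cannot tend to $r_+$, since the limit would have $K(x_+)=S(x_+)=0$. At a double zero with $x$ large, Lemma 3 gives $\omega^2=O(x^{-N})$ and $\kappa=O(x^{1-N})$. A limit as $x\to\infty$ would have $G\equiv0$, which is impossible. So the normalised trapped set is compact, and $|\omega|$ is bounded below on it.

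Finally let $U=V/f$. Near $\Gamma$, it has a nondegenerate minimum at a radius $r_0(\omega,y,\eta)$, which is smooth and conserved. The functions
$$\varphi_\pm=\xi\mp\operatorname{sgn}(r-r_0)\sqrt{(U(r)-U(r_0))/f}$$
are smooth, and $\mathsf p=f\varphi_+\varphi_--U(r_0)$. Their zero sets are invariant, and $\{\varphi_+,\varphi_-\}\ne0$ on $\Gamma$. Linearising in $(r,\xi)$ gives $\dot\varphi_\pm=\mp c_\pm\varphi_\pm$, with $c_\pm=(2\partial_r^2V)^{1/2}>0$ on $\Gamma$. ∎

The defining functions in this proof depend smoothly on $(\mu,a)$, and the bounds are locally uniform.

## 4. Resolvent estimates

Define
$$w_{p,\gamma}=(1+|\sigma|r)^{-p}(r^{-1}+|\sigma|)^\gamma .$$
Let $\|u\|_{k,p,\gamma}$ be the sum of the $L^2(r^{-1}dr\,dy)$ norms of $w_{p,\gamma}^{-1}Zu$, over products $Z$ of at most $k$ of the fields $r\partial_r,\Omega_{\alpha\beta}$. Throughout, $p<\nu$, $0<\gamma<d-2$, $k$ is large, and $\operatorname{Im}\sigma\ge0$.

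We use three published results, none of which is specific to a dimension.

- **Infinity** [V2; V3, Theorem 1.1]. For bounded $\sigma$, the Euclidean operator $P_0=e^{-i\sigma\rho}(-\Delta-\sigma^2)e^{i\sigma\rho}$, with $\rho$ smoothed near $0$, satisfies $\|u\|_{k,p,\gamma}\le C\|P_0u\|_{k,p+1,\gamma+2}$. For asymptotically Euclidean operators, [V2] also gives the corresponding regularity, adjoint and high-frequency estimates near infinity.
- **Horizon** [V1, §§2–3]. At radial sets as in Proposition 5(1), $H^k$ regularity above the threshold, which here is at most $1/2$, is controlled by $Pu\in H^{k-1}$. It propagates along bicharacteristics and up to a spacelike boundary. The dual and semiclassical versions also hold.
- **Trapping** [Dy]. At a trapped set as in Proposition 5(2), semiclassical control propagates from the incoming manifold into the trapped set, with polynomial loss in $|\sigma|$.

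Their combination is standard; see [HHV, Theorem 4.3] for Kerr and [P, §4] for $D=5$. Proposition 5 supplies its dynamical hypotheses.

**Proposition 6.** *The following hold, with constants locally uniform in the subextremal parameters.*

1. *For bounded $\sigma$ there is $R$ such that*
$$\|u\|_{k,p,\gamma}\le C\big(\|P(\sigma)u\|_{k,p+1,\gamma+2}+\|u\|_{L^2(r\le R)}\big). \tag{5}$$
2. *For bounded $\operatorname{Im}\sigma$ and large $|\sigma|$, $P(\sigma)$ is invertible between these spaces, on its graph domain, with polynomially bounded inverse.*
3. *For $\sigma\ne0$, $P(\sigma)$ is Fredholm of index zero, also after restriction to any set of azimuthal numbers. Moreover, $P(\sigma)u\in\mathcal A^{\nu+1}$ implies $u\in\mathcal A^\nu$. The kernel of $P(0)$ lies in $\mathcal A^{d-2}$.*

*Proof.* For $u$ supported in $r\ge R$, elliptic regularity gives
$$\|u\|_{k+2,p-2,\gamma}\lesssim\|u\|_{k,p,\gamma}+\|Pu\|_{k,p+1,\gamma+2}.$$
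By (2), $\|(\Box-\Box_0)u\|_{k,p+1,\gamma+2}\lesssim R^{3-d}\|u\|_{k+2,p-2,\gamma}$. For large $R$, the Euclidean estimate therefore applies to $P(\sigma)$.

In bounded $r$ and at bounded frequency, the characteristic set has $\omega=0$. There is no trapping on it, so the horizon estimates control $u$. Joining the two estimates with a cutoff in the elliptic region gives (5).

At high frequency, Proposition 5(3) shows that control propagates from the incoming radial sets to the whole characteristic set, using the trapping estimate at $\Gamma$. The errors are absorbed for large $|\sigma|$. Propagating in the opposite direction gives the adjoint estimates, and hence assertion (2) and the Fredholm property.

The index is locally constant in $\sigma$, so it vanishes by assertion (2). The torus action commutes with $P$, so this argument restricts to any set of azimuthal numbers. The regularity statements are those of [V1, V2], together with the expansion of decaying solutions of Poisson's equation. ∎

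We record three consequences.

**(A) $\mathcal E$ is finite.** Let $\mathfrak t=t+\int\tilde\chi(1-f)f^{-1}dr$, where $0\le\tilde\chi\le1$ equals $1$ near $[r_1,r_+]$ and $0$ for large $r$. By (1), $d\mathfrak t$ is timelike. Ordinary energy estimates bound the growth of finite-energy solutions by $e^{C\mathfrak t}$. A mode with $\operatorname{Im}\sigma>0$ has exponentially decaying data on $\{\mathfrak t=0\}$. So all modes satisfy $\operatorname{Im}\sigma\le C$.

By Proposition 6(2), their frequencies lie in a bounded set, locally uniformly in the parameters. Then (5) bounds $\partial_{\phi_j}u$ by $u$ in $L^2(r\le R)$. This bounds $m$.

**(B) The error term can be dropped.** Suppose a compact set of frequencies carries no mode. Then (5) holds there without its last term, uniformly for nearby parameters. Otherwise, a normalised sequence violating this has, by (5) and Rellich's theorem, a nonzero local limit, which is a mode.

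For fixed parameters, the same argument applies at all frequencies to functions with no component in $\mathcal E$. On such functions $P(\sigma)^{-1}$ exists for $\sigma\ne0$. A weak limit as $\sigma\to0$ gives $P(0)^{-1}:\mathcal A^d\to\mathcal A^{d-2}$. Since $\partial_\sigma P$ maps $\mathcal A^\nu$ to $\mathcal A^{\nu+1}$, the resolvent identity shows that $P(\sigma)^{-1}:\mathcal A^{\nu+1}\to\mathcal A^\nu$ is holomorphic in $\operatorname{Im}\sigma>0$ and smooth up to $\mathbb R\setminus\{0\}$.

**(C) Representation formula.** Let $h$ be as in Theorem 1, and put $\hat h=\int e^{i\sigma t_*}h\,dt_*$. For large $\operatorname{Im}\sigma$, uniqueness of finite-energy solutions identifies $\hat\Phi$ with $P(\sigma)^{-1}\hat h$. By (B) and Proposition 6(2), we may shift the contour to obtain
$$\Phi=\frac1{2\pi}\int_{\mathbb R}e^{-i\sigma t_*}P(\sigma)^{-1}\hat h(\sigma)\,d\sigma. \tag{6}$$

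## 5. Mode stability

### 5.1 General reductions

Let $u$ be a mode with azimuthal number $m$. Define $U$ by $e^{-i\sigma t_*}u=e^{-i\sigma t}U$.

*It suffices to show $U=0$ for $r>r_+$.* In that case $u$ vanishes to infinite order at $r_+$. In $r<r_+$, equation (1) shows that
$$E(r)=\int_{S^{d-1}}\big(|f||\partial_rU|^2-\bar U\mathsf LU+|U|^2/|f|\big)\,dy$$
satisfies $|\partial_rE|\le CE/(r_+-r)$. Since $E$ vanishes to infinite order, $E\equiv0$.

*Real frequencies.* Let $\sigma=\omega$ be real. Expand $U$ in normalised joint eigenfunctions $Y$ of the commuting self-adjoint elliptic operators $\mathsf G(x)$. For each $Y$, let $G(x)$ now denote the eigenvalue, and let $S=K^2-G$. Put $\Delta=\Pi-\mu x$, and let primes denote $d/dx$. The coefficient $R$ of $Y$ solves
$$4(\Delta R')'+\frac\Pi x\Big(\frac{K^2}f-S\Big)R=0. \tag{7}$$
Smoothness across the horizon and Frobenius theory give
$$R=c\,(x-x_+)^{i\alpha}\big(1+O(x-x_+)\big),\qquad\alpha=-\frac{K(x_+)}{f_r(r_+)}, \tag{8}$$
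where the last factor is analytic and $c\ne0$ unless $R=0$. The flux $\mathcal W=\Delta\operatorname{Im}(\bar RR')$ is constant on real intervals without singular points. On $(x_+,\infty)$ it equals $\alpha\Delta'(x_+)|c|^2$.

Suppose $\omega\ne0$ and $R\ne0$. By complex conjugation we may take $\omega>0$. The condition $u\in\mathcal A^\nu$ selects the outgoing solution
$$R\sim c'e^{i\omega r}r^{-\nu},\qquad c'\ne0. \tag{9}$$
This asymptotic and its derivative remain valid for large complex $r$ with $0\le\arg r\le\pi/2$ [O, Ch. 7, §2]. It gives $\mathcal W>0$, so
$$\alpha>0. \tag{10}$$

*Zero frequency.* If $\omega=0$ and $K(x_+)\ne0$, then $\mathcal W$ vanishes at infinity, so $c=0$.

Suppose instead that $\omega=K(x_+)=0$. For a covector with these two properties and $\eta\ne0$, the potential $V$ of §3 is negative just beyond $x_+$ and near infinity. By Proposition 4 it is negative throughout. The angular differentials of $\operatorname{Re}U$ and $\operatorname{Im}U$ have these two properties. Pairing (1) with $U$ gives
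$$\int_{r>r_+}J\Big(f|\partial_rU|^2-\frac{V(d_y\operatorname{Re}U)+V(d_y\operatorname{Im}U)}f\Big)dr\,dy=0 .$$
Hence $\partial_rU=0$, and $U=0$. So there is never a mode with $\sigma=0$.

*The case $a_jm_j=0$ for all $j$.* Here $K=\sigma$, so (10) excludes real nonzero frequencies. If $\operatorname{Im}\sigma>0$, then $U$ decays at both ends, and (1) gives
$$\sigma^2\int J\Big(F+\frac{1-f}f\Big)|U|^2=\int J\big(f|\partial_rU|^2-\bar U\mathsf LU\big)\ge0 .$$
This forces $U=0$. Thus $0\notin\mathcal E$ always, and $\mathcal E=\emptyset$ when $a=0$.

### 5.2 No real modes when $N=2$

Now $\Delta=(x-x_+)(x-x_-)$ with $0\le x_-<x_+$. For a real constant $\Lambda$,
$$\frac{\Pi G}x=\omega^2x-\Lambda-m_1^2\frac{x+a_2^2}{x+a_1^2}-m_2^2\frac{x+a_1^2}{x+a_2^2}.$$
Equation (7) becomes $4\Delta(\Delta R')'+qR=0$, where $q=\Delta\Pi G/x+\mu\Pi K^2$. The poles cancel, so $q$ is a real polynomial.

We have $q(x_-)\ge0$. This is clear if $x_->0$. If $x_-=0$, say $a_2=0$, then $q(0)=x_+a_1^2m_2^2$. So the exponents at $x_-$ are $\pm i\beta$ with $\beta\ge0$.

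Suppose $R\ne0$ and $\omega>0$. Continue $R$ to the upper half of the $x$-plane. By (8) and (10), on $(x_-,x_+)$ we have
$$\mathcal W=e^{-2\pi\alpha}\alpha\Delta'(x_+)|c|^2>0 .$$
Near $x_-$ put $s=\log(x-x_-)$ and $\vartheta=\operatorname{Im}s$. To leading order, $R=Ae^{i\beta s}+Be^{-i\beta s}$ if $\beta>0$, and $R=A+Bs$ if $\beta=0$. For $\vartheta\in\{0,\pi\}$, the quantity $\mathcal W/(x_+-x_-)$ equals, respectively,
$$\beta\big(|B|^2e^{2\beta\vartheta}-|A|^2e^{-2\beta\vartheta}\big)\qquad\text{or}\qquad\vartheta|B|^2-\operatorname{Im}(\bar AB).$$
Both expressions are nondecreasing in $\vartheta$. Hence $\mathcal W>0$ on $(-\infty,x_-)$ as well. But by (9), $R$ decays exponentially in $\sqrt{|x|}$ as $x\to-\infty$, so $\mathcal W=0$ there. This is a contradiction.

The use of complex continuation here is inspired by the monodromy method for quasinormal frequencies [MN].

### 5.3 No real modes for a single spin when $N\ge3$

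We apply Hille's Green transform [Hi] along a suitable curve. Suppose $R\ne0$ and $\omega>0$. We may take $a_1>0$ and rescale so that $x_+=1$. Put $n=N-2\ge1$ and $b=a_1^2$. Then
$$\Delta=xA,\qquad A=x^{n+1}-1+b(x^n-1),\qquad K=\omega\frac{x-x_0}{x+b},$$
where $a_1m_1=\omega(x_0+b)$. By (10), $x_0>1$.

**The angular bound.** Let $\ell=\sum_{\gamma\ge3}(\|\Omega_{1\gamma}Y\|^2+\|\Omega_{2\gamma}Y\|^2)$ and $w=\|\varrho_1Y\|^2\le1$. From $G=\langle\mathsf GY,Y\rangle$ we get
$$S=\frac\lambda{x+b}+\frac{\tilde\lambda}x,\qquad\tilde\lambda\ge0,\qquad\lambda=m_1^2-2a_1\omega m_1+b\omega^2w+\ell .$$
The identity $y_\gamma\Omega_{12}=y_2\Omega_{1\gamma}-y_1\Omega_{2\gamma}$ gives $\ell\ge m_1^2(1-w)$. Since $m_1>a_1\omega$,
$$\lambda\ge(m_1-a_1\omega)^2=\omega^2x_0^2/b. \tag{11}$$

By (7), $v=x^{1/2}R$ solves $4(Av')'+Bv=0$, where
$$B=x^{n-1}\Big[\omega^2\frac{x^n(x-x_0)^2}A-\lambda-\tilde\lambda\Big(1+\frac bx\Big)-H\Big],$$
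$$H=2n+1+\frac{(2n-1)b}x+\frac{1+b}{x^{n+1}} .$$

**The curve.** Let $\delta=\pi/(n+1)$ and $\mathsf e=e^{in\delta}$. Define $x(s)$ by
$$x^n=1+s\mathsf e,\qquad s>0,\qquad x(0)=1 .$$
Its argument $\theta$ increases from $0$ to $\delta$, and $\dot x=\mathsf e/(nx^{n-1})$. In the sector $0<\arg x<\delta$ we have $\operatorname{Im}A>0$, so $v$ continues analytically there. Along the curve,
$$\frac d{ds}\operatorname{Im}(4A\bar vv')=4\operatorname{Im}(A\bar{\dot x})\,|v'|^2-\operatorname{Im}(B\dot x)\,|v|^2. \tag{12}$$
By (8), $\operatorname{Im}(A\bar vv')\to\alpha A'(1)|c|^2e^{-2\alpha n\delta}>0$ as $s\to0$. By (9), it tends to $0$ as $s\to\infty$. We obtain a contradiction by showing that the right side of (12) is nonnegative.

Since $\frac d{ds}x^{n+1}=\frac{n+1}n\mathsf ex$, we can write
$$A=s\mathsf e(b+\zeta),\qquad\zeta=\frac{n+1}{ns}\int_0^sx(s')\,ds',\qquad0\le\arg(b+\zeta)\le\arg\zeta\le\theta .$$
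Therefore $\arg(A\bar{\dot x})=\arg(b+\zeta)+(n-1)\theta\in[0,\pi]$, which handles the first term.

For the second term, note that $\operatorname{Im}\mathsf e$ and $\operatorname{Im}(\mathsf e/x)$ are positive. By (11), it remains to prove
$$\operatorname{Im}(\mathsf eH)\ge0,\qquad \operatorname{Im}\Big(\mathsf e\Big[\frac{x^n(x-x_0)^2}A-\frac{x_0^2}b\Big]\Big)\le0. \tag{13}$$

**The first inequality in (13).** It suffices to show that $-\operatorname{Im}(\mathsf e/x^{n+1})$ is at most both $\operatorname{Im}\mathsf e$ and $\operatorname{Im}(\mathsf e/x)$.

Put $\psi=n(\delta-\theta)$, so that $\arg(\mathsf e/x^{n+1})=\psi-\theta$. There is nothing to prove unless $\psi<\theta$. The equation of the curve gives $|x|^n\sin\psi=\sin\delta$. So in that case $|x|>1$, and
$$-\operatorname{Im}\frac{\mathsf e}{x^{n+1}}=\frac{\sin(\theta-\psi)}{|x|^{n+1}}\le\frac{\sin\delta}{|x|^{n+1}}=\frac{\sin\psi}{|x|}.$$
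This is at most $\sin\delta=\operatorname{Im}\mathsf e$. It is also at most $\sin(n\delta-\theta)/|x|=\operatorname{Im}(\mathsf e/x)$, because $\psi\le n\delta-\theta\le\pi-\psi$.

**The second inequality in (13).** The expression inside the imaginary part equals
$$\frac{x_0^2}{s(b+\zeta)}\;-\;\frac{x_0^2\,\mathsf e\zeta}{b(b+\zeta)}\;+\;\frac x{s(b+\zeta)}\,x^n(x-2x_0).$$
The first term has nonpositive imaginary part. So does the second, with its sign, since $\arg\frac{\mathsf e\zeta}{b+\zeta}\in[n\delta,\pi]$.

For the third term, observe that $\arg(\mathsf e\dot x)=2n\delta-(n-1)\theta\in[\pi,2\pi]$. Thus $\operatorname{Im}(\mathsf ex)$ is nonincreasing, and is at most $\sin\delta$. Integrating,
$$\operatorname{Im}x^{n+1}\le\tfrac{n+1}n\,s\sin\delta\le2x_0\operatorname{Im}x^n .$$
Hence $\arg\big(x^n(x-2x_0)\big)\in[\pi,\pi+n\theta]$. Also $\arg\frac x{b+\zeta}\in[0,\theta]$. So the third term has argument in $[\pi,2\pi]$. This proves (13) and excludes real modes.

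### 5.4 Proof of Theorem 2

Openness follows from (A) and (B). To exclude growing modes we use a continuity argument in the parameters, as in [H3].

Each family in Theorem 2 is connected and contains parameters with $a=0$, where $\mathcal E=\emptyset$. By §§5.1–5.3, no member has a real mode. It remains to show that $\mathcal E=\emptyset$ is a closed condition within the family.

Let $P_j\to P$ correspond to a convergent sequence of parameters, where the $P_j$ have no modes. Suppose $P(\sigma_0)u=0$ with $\operatorname{Im}\sigma_0>0$ and $u\in\mathcal A^\nu$. Then $h_j=P_j(\sigma_0)u\to0$ in $\mathcal A^{\nu+1}$.

For large $C$, $P$ has no mode on the boundary of the rectangle $[-C,C]+i[0,C]$. Apply (B) with $p=\gamma=1/4$, for which $w_{p,\gamma}=r^{-1/4}$. It shows that $P_j(\sigma)^{-1}h_j\to0$ uniformly on this boundary. Each of these functions is bounded and holomorphic inside the rectangle, and continuous up to the boundary except possibly at $0$. The maximum principle gives $u=P_j(\sigma_0)^{-1}h_j\to0$. Thus $u=0$. ∎

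## 6. Proof of Theorem 1

We have shown that $\mathcal E$ is finite and $0\notin\mathcal E$. For the asymptotics, we subtract an explicit wave and write the remainder as a time derivative. Time integration is borrowed from [AAG], and the use of conormal resolvent bounds from [H2].

Write $t$ for $t_*$. A time translation changes $W$ by $O(W/t)$, so we may assume $h$ is supported in $t>1$. In this section, all $O(\cdot)$ bounds are for $t\ge1$ and include all derivatives along $t\partial_t$, $r\partial_r$ and $\Omega_{\alpha\beta}$.

### Step 1: the model wave

The retarded fundamental solution of $\Box_0$ is $c_d(T^2-\rho^2)_+^{-\nu}$ in $T>0$, with the power defined by analytic continuation. Choose $\chi\in C_c^\infty((2,3))$ with $\int\chi=1$. Convolution in $T$ gives
$$\Phi_1=c_d\big\langle s_+^{-\nu},\ \chi(T-\rho-s)(s+2\rho)^{-\nu}\big\rangle .$$
Since $T-\rho=t+O(r^{-1})$, we have $\Phi_1=c_dW+O(W/t)$ for large $r$.

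Use a radial cutoff to glue $\Phi_1$ at large $r$ to $c_dt^{1-d}\int_{-\infty}^t\chi$ at bounded $r$. Call the result $\Phi_0$. It has azimuthal number $0$, is supported in $t>1$, and satisfies
$$\Phi_0=c_dW+O(W/t),\qquad\Box\Phi_0=O\Big(\frac{r^{1-d}W}{t+r}\Big). \tag{14}$$
For bounded $r$, the second bound holds because $\Phi_0=c_dt^{1-d}+O(t^{-d})$ and $\Box1=0$. For large $r$, it follows from (2) and $r\partial_r\Phi_0=O(rW/(t+r))$.

For any smooth $v$ on $X$, the angular derivatives integrate to zero, so
$$\int_{r_+<r<R}P(0)v\;JF\,dr\,dy=-\int_{r=R}Jf\,\partial_rv\,dy. \tag{15}$$
For large $r$, $\int\Phi_0\,dt$ is the Newtonian potential. Applying (15) to it gives $\int_{r>r_+}\Box\Phi_0\,d\mathrm{vol}_g=1$.

### Step 2: the remainder is a time derivative

Put $h_0=h-M\Box\Phi_0$. Then $\int h_0\,dt$ lies in $\mathcal A^{d+1}$ and has integral zero over $r>r_+$. Let
$$v=P(0)^{-1}\int h_0\,dt\in\mathcal A^{d-2}.$$
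By (2), the Euclidean Laplacian of $v$ lies in $\mathcal A^{d+1}$ for large $r$. Hence $v$ is a multiple of $\rho^{2-d}$ modulo $\mathcal A^{d-1}$. By (15) the multiple is zero, so $v\in\mathcal A^{d-1}$.

By (2), $\Box(\chi v)$ is compactly supported in $t$ with values in $\mathcal A^d$. Its time integral is $P(0)v=\int h_0\,dt$. So by (14), for every $\epsilon>0$,
$$h_1:=\int_{-\infty}^t\big(h_0-\Box(\chi v)\big)\,dt'=O\Big(\frac{r^{1-d+\epsilon}\,t^{2-d}}{t+r}\Big). \tag{16}$$
For real $\sigma$ we have $\hat\Phi_0(\sigma)\in\mathcal A^\nu$, because $\nu>1$. Injectivity of $P(\sigma)$ and (6) now give
$$\Phi-M\Phi_0=\chi v+\partial_t\Psi,\qquad\hat\Psi:=P(\sigma)^{-1}\hat h_1. \tag{17}$$

### Step 3: decay of $\Psi$

Away from $\sigma=0$, $\hat\Psi$ is smooth and rapidly decreasing with values in $\mathcal A^\nu$, by Proposition 6 and (B).

For $0<|\sigma|\le1$, let $\mathcal C(p,\gamma)$ consist of the functions whose derivatives along $\sigma\partial_\sigma$, $r\partial_r$ and $\Omega_{\alpha\beta}$ are all bounded by $C_\epsilon(r/|\sigma|)^\epsilon w_{p,\gamma}$, for every $\epsilon>0$. We have
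$$r^{-1}w_{p,\gamma}=w_{p+1,\gamma+1},\qquad|\sigma|w_{p,\gamma}\le w_{p,\gamma+1}.$$
By (2), $\partial_\sigma P$ gains a factor $r^{-1}$ and $\partial_\sigma^2P$ gains $r^{-2}$. In particular, $\sigma\partial_\sigma P$ maps $\mathcal C(\nu,\gamma)$ to $\mathcal C(\nu+1,\gamma+2)$. So (B), Sobolev embedding and commutation with $\sigma\partial_\sigma$ give
$$P(\sigma)^{-1}:\mathcal C(\nu+1,\gamma+2)\to\mathcal C(\nu,\gamma),\qquad0\le\gamma\le d-2 .$$
The $\epsilon$-losses allow the endpoint exponents.

By (16), $\hat h_1\in\mathcal C(d,d)$, and $\partial_\sigma^j\hat h_1\in\mathcal C(d-1,d-1)$ for $1\le j\le d-2$. So $\partial_\sigma^j\hat h_1\in\mathcal C(\nu+1,d-j)$ for $0\le j\le d-2$. Induction using
$$P\,\partial_\sigma^j\hat\Psi=\partial_\sigma^j\hat h_1-j(\partial_\sigma P)\partial_\sigma^{j-1}\hat\Psi-\tbinom j2(\partial_\sigma^2P)\partial_\sigma^{j-2}\hat\Psi$$
yields
$$\partial_\sigma^j\hat\Psi\in\mathcal C(\nu,d-2-j),\qquad0\le j\le d-2. \tag{18}$$
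For $j\le d-3$, the two one-sided limits at $\sigma=0$ exist and lie in $\mathcal A^1$. Inductively they solve the same equation, so they agree by injectivity of $P(0)$. The derivatives in (18) are therefore also the distributional derivatives.

To estimate an inverse Fourier transform, split it smoothly at $|\sigma|=1/t$ and integrate by parts repeatedly in $|\sigma|\gtrsim1/t$. The case $j=d-2$ of (18) gives
$$t^{d-2}\Psi=O\big((tr)^\epsilon t^{-1}\big).$$
For $r\ge t$, use the case $j=0$ and $w_{\nu,d-2}=r^{-\nu}(r^{-1}+|\sigma|)^{\nu-1}$. This gives $\Psi=O(r^{-\nu+\epsilon}t^{-\nu})$.

Together these bounds say $\Psi=O((t+r)^\epsilon W)$. By (17),
$$\Theta:=\Phi-M\Phi_0=O\big((t+r)^\epsilon\,W/t\big). \tag{19}$$

### Step 4: null infinity

For $r\lesssim t$, (19) is the required estimate. For large $r\ge t$, the equation $\Box\Theta=h_0$ and the bounds (2), (14) and (19) give
$$\partial_t\partial_r(r^\nu\Theta)=O(r^{-2+\epsilon}t^{-\nu-1}).$$
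Integrate in $t$ from the surface $t=r$, where (19) applies. This gives $\partial_r(r^\nu\Theta)=O(r^{-2+\epsilon}t^{-\nu})$. Integrating in $r$ from the same surface shows that
$$r^\nu\Theta=O(t^{-\nu-1+\epsilon}),$$
and that $r^\nu\Theta$ has a limit as $r\to\infty$. The same argument applies to all derivatives.

Thus $\Theta=O(t^{-1+\epsilon}W)$ everywhere. Together with (14) and the formula for $\Phi_1$, this proves Theorem 1. ∎

For $d=4$ we have $c_d=-1/(4\pi^2)$, in agreement with the constant in [P].
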